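\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}

\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hf}{\mathcal{H}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Sf}{\mathcal{S}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Ft}{\mathbb{F}_2}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{The sharp lower bound on tunnel number degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that $t(K_1\#\cdots\# K_n)\geq \frac{d}{2d-1}\,s$ for non-trivial knots $K_i\subset S^3$ whose tunnel numbers $t(K_i)$ have maximum $d$ and sum $s$. Together with Schirmer's lower bound $d$, this gives the exact minimum for every $d$ and $s$. As consequences we determine all triples $(t(K_1),t(K_2),t(K_1\# K_2))$, and show that the degeneration ratio of tunnel number has supremum $1/2$, which is never attained.
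\end{abstract}

\maketitle

For a knot $K\subset S^3$ with exterior $E(K)$, the tunnel number $t(K)$ is one less than the Heegaard genus of $E(K)$. Equivalently, it is the least number of properly embedded arcs whose exterior in $E(K)$ is a handlebody.

Tunnel number is not additive under connected sum. The elementary bound $t(K_1\# K_2)\leq t(K_1)+t(K_2)+1$ is attained for all positive values of $t(K_1)$ and $t(K_2)$ \cite{KR}. In the other direction, Morimoto found knots realizing ``$2+1=2$'' \cite{Mor1}, and Nogueira found knots realizing ``$3+2=3$'' \cite{Nog}. The loss can be arbitrarily large \cite{Kob}, even for prime knots \cite{LQ}. Its relative size is measured by the \emph{degeneration ratio}
\[
1-\frac{t(K_1\#\cdots\# K_n)}{t(K_1)+\cdots+t(K_n)}
\]
of Scharlemann and Schultens \cite{SS2}. To our knowledge the largest ratio established so far for knots is Nogueira's $2/5$; a family conjectured to approach $3/7$ appears in \cite{Sch1}.

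Several lower bounds are known. A sum of $n$ non-trivial knots has tunnel number at least $n$ \cite{Nor}, \cite{SS1}, and sums of small knots do not degenerate \cite{MS}; a common generalization is proved in \cite{TT1}. For prime summands the degeneration ratio is at most $2/3$, and at most $3/5$ if no summand is a $2$-bridge knot \cite{SS2}. Finally, Schirmer \cite{Sch2} proved that $t(K_1\# K_2)\geq\max\{t(K_1),t(K_2)\}$, and Li \cite{Li} extended this by showing that the tunnel number of a satellite knot is at least that of its pattern.

Here we prove that if $K_1,\ldots,K_n$ are non-trivial knots and $d=\max_i t(K_i)$, then
\[
t(K_1\#\cdots\# K_n)\ \geq\ \max\Big\{\,d,\ \frac{d}{2d-1}\sum_{i=1}^n t(K_i)\Big\}.
\]
The first term is Schirmer's theorem, which we quote. The second is new, and its proof is independent of the first. We also show that the right side, rounded up, is attained for every value of the maximum and the sum. In particular the degeneration ratio is always less than $1/2$, for any number of summands, and we find pairs of prime knots whose ratio approaches $1/2$. For two summands the answer is complete: given $a\geq b\geq 1$, the possible values of $t(K_1\# K_2)$ with $t(K_1)=a$ and $t(K_2)=b$ are exactly the integers from $\max\{a,b+1\}$ to $a+b+1$.

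The proof runs as follows. A minimal Heegaard splitting for $K=K_1\#\cdots\# K_n$ induces a multiple bridge surface, in the sense of Taylor and Tomova \cite{TT1}, for each summand. This surface has a net extent $x_i\geq 1$ and a net genus $g_i\geq 0$, with $\sum x_i\leq t(K)$ and $\sum g_i\leq t(K)+1$. If it could be amalgamated to a single bridge surface we would have $t(K_i)\leq x_i$. The obstruction comes from \emph{ghost arcs}, each of which can be removed at the price of one tunnel. The main point is that if one amalgamates from the leaves of the dual tree towards a well chosen root, then at most $\max\{0,g_i-1\}$ ghost arcs have to be paid for. One more unit is saved at the highest point of the decomposing annuli. The extremal examples are built from a stack of twice-punctured tori, and their tunnel numbers are detected by the homology of a finite cover.

Section 1 treats \emph{marked compression bodies} and proves the amalgamation estimate, Proposition \ref{key}. Section 2 constructs the surfaces for the summands (Theorem \ref{cut}). Section 3 builds the examples, which we call \emph{zigzag knots}. Section 4 contains the lower bound (Theorem \ref{main}), its sharpness (Theorem \ref{sharp}), and their consequences.

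All manifolds are compact and orientable, and $I=[0,1]$. We write $\eta(\cdot)$ for a regular neighborhood and $|\cdot|$ for the number of components. The genus $g(F)$ of a closed surface is the sum of the genera of its components. The rank of $\pi_1(E(K))$ is $r(K)$, so that $r(K)\leq t(K)+1$. For $b\geq1$, a \emph{$(g,b)$-decomposition} of $K$ is a genus $g$ Heegaard splitting of $S^3$ in which each handlebody meets $K$ in $b$ trivial (simultaneously boundary-parallel) arcs. We use the standard facts that such a decomposition gives $t(K)\leq g+b-1$, and that a $(g,1)$-decomposition of $K$ and a $(g',1)$-decomposition of $K'$ give a $(g+g',1)$-decomposition of $K\# K'$.

\section{Marked compression bodies}

\begin{definition}
A \emph{pair} is a $3$-manifold together with a properly embedded $1$-manifold, which we usually omit from the notation. A \emph{plain $k$-handle} is $D^k\times D^{3-k}$ with the empty $1$-manifold. A \emph{marked $k$-handle} is $D^k\times D^{3-k}$ with one arc: an unknotted arc if $k=0$ or $3$, the core if $k=1$, and the cocore if $k=2$. Handles are always attached by homeomorphisms of pairs. A \emph{product piece} is $F\times I$ with finitely many vertical arcs, where $F$ is a closed connected surface, possibly a sphere.
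\end{definition}

\begin{definition}
A \emph{marked compression body} is a connected pair $C$ obtained from a disjoint union of product pieces and $0$-handles by attaching $1$-handles away from the surfaces $F\times\{0\}$. The handles may be plain or marked. The union of the surfaces $F\times\{0\}$ is $\partial_-C$, and the remaining boundary component is $\partial_+C$.

A \emph{ghost arc} is a component of the $1$-manifold with both ends on $\partial_-C$. The \emph{ghost graph} has the components of $\partial_-C$ as vertices and the ghost arcs as edges. Its first Betti number is denoted $\gamma(C)$.
\end{definition}

\begin{obs}\label{attach}
A connected pair obtained from a disjoint union of marked compression bodies by attaching $1$-handles along their positive boundaries is a marked compression body, since the feet of the new handles can be isotoped off the old $1$-handles.
\end{obs}

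\begin{lem}\label{normal}
A marked compression body $C$ can be built so that each marked $1$-handle either has both feet on product pieces, or has both feet on one $0$-handle. Handles of the first kind then correspond bijectively to ghost arcs, and handles of the second kind to closed components of the $1$-manifold. Moreover
\[
\gamma(C)\leq g(\partial_+C)-g(\partial_-C).
\]
\end{lem}

\begin{proof}
Suppose a marked $1$-handle $h$ joins a $0$-handle $B$ to $P$, where $P$ is a product piece or another $0$-handle. Then $B\cup h$ is a ball with an unknotted arc, attached to $P$ along a once-punctured disk. So $P\cup h\cup B$ is homeomorphic to $P$ as a pair and can be regarded as a single piece. Repeating this gives the required description, which we call a \emph{normal form}.

The graph with a vertex for each product piece or $0$-handle and an edge for each $1$-handle has first Betti number $g(\partial_+C)-g(\partial_-C)$. In normal form it contains the ghost graph.
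\end{proof}

\begin{definition}
A \emph{splitting} $\Hf$ of a knot $K\subset S^3$ is a finite collection of disjoint closed connected surfaces transverse to $K$, each designated \emph{thin} or \emph{thick}, with the following property. The thin surfaces cut $(S^3,K)$ into \emph{regions}, and each region contains exactly one thick surface, which divides it into two marked compression bodies and is the positive boundary of both.

For a connected surface $S$ put $e(S)=g(S)-1+\frac12|S\cap K|$. The \emph{net extent} and \emph{net genus} of $\Hf$ are
\[
x(\Hf)=\sum_{H\text{ thick}}e(H)-\sum_{F\text{ thin}}e(F),\qquad
g(\Hf)=\sum_{H\text{ thick}}g(H)-\sum_{F\text{ thin}}g(F).
\]
Closed surfaces in $S^3$ separate, so the regions and thin surfaces are the vertices and edges of a tree. A \emph{leaf} is a region bounded by exactly one thin surface $F$. We write a leaf as $V\cup_HC$, where $\partial_-V=\emptyset$ and $\partial_-C=F$.
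\end{definition}

\begin{rmk}
These notions are due to Taylor and Tomova \cite{TT1}, who speak of v.p.-compressionbodies and multiple v.p.-bridge surfaces. We do not need their orientation conditions. Lemma \ref{amalg} is a case of the amalgamation of such surfaces \cite{Tay}, \cite{TT2}, which extends that of Schultens \cite{Schu}, and Corollary \ref{unknot} is a form of the unknot detection theorem of \cite{TT1}. We prove both in the form we need. The new ingredient in this section is Proposition \ref{key}(2).
\end{rmk}

\begin{lem}\label{single}
If $\Hf$ consists of a single thick surface $H$, then $t(K)\leq x(\Hf)$.
\end{lem}

\begin{proof}
Let $|H\cap K|=2b$, and put both sides of $H$ in normal form. If $b>0$ there are no marked $1$-handles, so $H$ gives a $(g(H),b)$-decomposition. If $b=0$, then $K$ is a core of one of the two handlebodies and $H$ is a Heegaard surface of $E(K)$. In both cases $t(K)\leq g(H)+b-1$.
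\end{proof}

\begin{lem}\label{push}
Let $V\cup_HC$ be a leaf of $\Hf$. By an isotopy of $H$ inside the leaf one can obtain a splitting in which $C$ has no ghost arcs, and whose net extent is $x(\Hf)+\gamma(C)$.
\end{lem}

\begin{proof}
The ghost graph of $C$ has one vertex, so there are $\gamma(C)$ ghost arcs. In normal form each runs through one marked $1$-handle $h$. Push the middle part of the core of $h$ radially across $H$. In $V$ this creates a small trivial arc, which amounts to adding a marked $0$-handle and a plain $1$-handle. In $C$, the middle of $h$ becomes a plain $1$-handle. Each end of $h$ becomes a ball with an unknotted arc, which is absorbed into the product piece as in Lemma \ref{normal}. So one ghost arc disappears and $|H\cap K|$ increases by two. This isotopy of $K$ can equally be viewed as an isotopy of $H$.
\end{proof}

\begin{lem}\label{amalg}
Let $X=V\cup_HC$ be a leaf with boundary $F$, where $C$ has no ghost arcs. Let $X'=C'\cup_{H'}V'$ be the adjacent region, with $F\subset\partial_-C'$. Then $X\cup X'$ is divided by a surface $H''$ into marked compression bodies $C''$ and $V''$ with positive boundary $H''$, such that:
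\begin{enumerate}
\item replacing $H$, $F$, $H'$ by $H''$ changes neither $x(\Hf)$ nor $g(\Hf)$;
\item $|H''\cap K|\geq|H'\cap K|$;
\item $\partial_-V''=\partial_-V'$ and $\gamma(V'')=\gamma(V')$;
\item $\partial_-C''=\partial_-C'-F$ and $\gamma(C'')\leq\gamma(C')$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $C$ and $C'$ in normal form. Let $\Z$ and $\Z'$ be what remains of them after deleting the product pieces over $F$. Then $\Z$ meets its product piece in a union of disks $\D$, which misses $K$ because $C$ has no ghost arcs. Likewise $\Z'$ meets its product piece in a union of disks $\D'$, each meeting $K$ at most once. Project $\D$ and $\D'$ to $F$. After changing one product structure by an isotopy of $F$ fixing $F\cap K$, they are disjoint.

Collapse the two product pieces onto $F$. This does not change the pair $X\cup X'$ up to homeomorphism. Now $\Z'$ meets $V$ in $\D'$, and $\Z$ meets $V'$ in $\D$. By Observation \ref{attach},
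\[
C''=V\cup\Z'\qquad\text{and}\qquad V''=V'\cup\Z
\]
are marked compression bodies, and they have the stated negative boundaries. Their common positive boundary $H''$ satisfies
\[
\chi(H'')=\chi(H)+\chi(H')-\chi(F),\qquad |H''\cap K|=|H\cap K|+|H'\cap K|-|F\cap K|.
\]
This proves (1). Every arc in $C$ that starts on $F$ ends on $H$, so $|H\cap K|\geq|F\cap K|$, which gives (2). Since $\D$ misses $K$, the ghost arcs of $V''$ are those of $V'$, which gives (3).

A ghost arc of $C''$ is a chain of ghost arcs of $C'$ joined by arcs in $V$. It therefore determines an edge path, with the same endpoints, in the ghost graph of $C'$. No edge is used twice by these paths. So the cycle space of the ghost graph of $C''$ injects into that of $C'$, which gives (4).
\end{proof}

\begin{prop}\label{key}
Let $\Hf$ be a splitting of $K$ and let $H_0$ be any of its thick surfaces. Then
\begin{enumerate}
\item $g(H_0)\leq g(\Hf)$;
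\item $t(K)\leq x(\Hf)+g(\Hf)-g(H_0)$;
\item $e(H_0)\leq x(\Hf)$.
\end{enumerate}
\end{prop}

\begin{proof}
Root the tree of regions at the region containing $H_0$. For each other thick surface $H$, let $F_H$ be the boundary component of its region which leads towards the root. Let $C_H$ be the marked compression body of that region which contains $F_H$. Put
\[
\Gamma(\Hf)=\sum_{H\neq H_0}\gamma(C_H).
\]
Each thin surface is $F_H$ for exactly one $H$. So by Lemma \ref{normal},
\begin{equation}\label{budget}
0\leq\Gamma(\Hf)\leq\sum_{H\neq H_0}\big(g(H)-g(F_H)\big)=g(\Hf)-g(H_0).
\end{equation}
This proves (1).

If there is more than one region, choose a leaf $V\cup_HC$ other than the root. Then $C=C_H$. Apply Lemma \ref{push}, which increases $x$ and decreases $\Gamma$ by the same amount. Then apply Lemma \ref{amalg}, letting $X\cup X'$ take the place of $X'$ in the rooted tree. This leaves $x$ unchanged. If $X'$ is not the root, then $C_{H'}$ is $V'$ or $C'$, and it is replaced by $V''$ or $C''$ respectively. So $\Gamma$ does not increase.

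In this step $x+\Gamma$ does not increase, the net genus is constant, and the number of points of $K$ on the thick surface of the root does not decrease. Repeating it, we reach a single thick surface of genus $g(\Hf)$ which meets $K$ in $2b\geq|H_0\cap K|$ points, where by \eqref{budget}
\[
g(\Hf)+b-1\ \leq\ x(\Hf)+\Gamma(\Hf)\ \leq\ x(\Hf)+g(\Hf)-g(H_0).
\]
Lemma \ref{single} now gives (2). Also $e(H_0)\leq g(H_0)+b-1\leq x(\Hf)$, which is (3).
\end{proof}

\begin{cor}\label{unknot}
Every splitting $\Hf$ of a non-trivial knot satisfies $x(\Hf)\geq1$.
\end{cor}

\begin{proof}
Net extent is an integer. We show that $x(\Hf)\leq0$ forces $K$ to be trivial, by induction on the number of regions. For one region this is Lemma \ref{single}. Otherwise let $X=V\cup_HC$ be a leaf with boundary $F$. If $C$ has no ghost arcs, Lemma \ref{amalg} completes the inductive step.

Suppose $C$ has a ghost arc. Then $g(H)>g(F)$ by Lemma \ref{normal}, while $e(H)\leq0$ by Proposition \ref{key}(3). So $H$ is a torus disjoint from $K$, the surface $F$ is a sphere, and $K\cap X$ is a single ghost arc. The exterior of this arc in the ball $X$ is homeomorphic to the solid torus $V$, so the arc is unknotted. We may therefore replace $H$ by a parallel copy of $F$. Both surfaces have $e=0$, so $x(\Hf)$ is unchanged, and we are in the previous case.
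\end{proof}

\begin{lem}\label{handles}
Suppose $(S^3,K)$ is built by attaching handles one at a time, in any order of indices, with $p_k$ plain and $w_k$ marked $k$-handles. Then $K$ has a splitting $\Hf$ with
\[
x(\Hf)=p_1-p_0,\qquad g(\Hf)=1+(p_1-p_0)+(w_1-w_0).
\]
If the boundary at some stage has a component of genus at least two, then $\Hf$ has a thick surface of genus at least two.
\end{lem}

\begin{proof}
Insert a collar of the whole boundary before each attachment, and take the boundary components of all intermediate stages as thin surfaces. Each region contains at most one handle and is a marked compression body. Its positive boundary is its upper boundary if it contains a handle of index $0$ or $1$, and its lower boundary otherwise. Take a parallel copy of the positive boundary as the thick surface.

Each thin surface belongs to the lower boundary of exactly one region. So $x(\Hf)$ is the total change in $\frac12(|S\cap K|-\chi(S))$, where $S$ is the current boundary, caused by the handles of index $0$ and $1$. A plain $0$-handle contributes $-1$, a plain $1$-handle contributes $1$, and marked handles contribute $0$. There is one more thick surface than thin, so in the same way $g(\Hf)-1$ is the total change in $-\frac12\chi(S)$ caused by these handles. The last claim follows from Lemma \ref{normal}.
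\end{proof}

\section{Decomposing annuli in the knot exterior}

\begin{conv}
In this section $K=K_1\#\cdots\# K_n$, where $n\geq2$ and each $K_i$ is non-trivial, and $E=E(K)$. Nested decomposing spheres give a union $\A\subset E$ of $n-1$ disjoint essential annuli with meridional boundary. These cut $E$ into pieces $E_i\cong E(K_i)$.
\end{conv}

\begin{definition}
Let $\B$ be a union of disjoint annuli properly embedded in a $3$-manifold $M$, and let $f$ be a Morse function on $M$ which is locally constant on $\partial M$. We call $f$ \emph{adapted} to $\B$ if it has no critical points on $\B\cup\partial M$, and each annulus of $\B$ has coordinates $S^1\times I$ in which $f$ is a Morse function of the second coordinate alone. The critical set of $f|_\B$ then consists of \emph{minimum circles} and \emph{maximum circles}. We write $c_k(f)$ for the number of critical points of $f$ of index $k$.
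\end{definition}

\begin{rmk}\label{facts}
Let $\B$ be a union of disjoint incompressible annuli properly embedded in an ordinary compression body $C$. As in \cite{Sch2}, an annulus is \emph{spanning} if it meets both $\partial_-C$ and $\partial_+C$, and \emph{horizontal} if its boundary lies in $\partial_+C$. We use three standard facts; see \cite[Section 4]{SS2} and \cite[Propositions 1.9 and 1.10]{Sch2}.
\begin{itemize}
\item[(a)] An annulus of $\B$ with boundary in $\partial_-C$ is parallel into $\partial_-C$.
\item[(b)] If every annulus is spanning, then $C$ is obtained from a product $\partial_-C\times I$, in which $\B$ is vertical, by adding $0$- and $1$-handles disjoint from $\B$.
\item[(c)] If every annulus is spanning or horizontal, and at least one is horizontal, then some horizontal annulus has a boundary-compressing disk which meets $\B$ only in an essential arc of that annulus.
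\end{itemize}
\end{rmk}

\begin{lem}\label{level}
Let $C$ be a disjoint union of compression bodies and balls, and let $\B\subset C$ be a union of disjoint incompressible annuli, each spanning or horizontal. Then there is a Morse function $f\colon C\to I$ adapted to $\B$, with $f^{-1}(0)=\partial_-C$ and $f^{-1}(1)=\partial_+C$, all of whose critical points have index $0$ or $1$.
\end{lem}

\begin{proof}
We use induction on the number of horizontal annuli, starting from Remark \ref{facts}(b). Let $A$ be the annulus and $\Delta$ the disk given by Remark \ref{facts}(c). Let $W$ be the union of $\eta(\Delta)$ with a thin collar of $A$ on the side of $\Delta$. This is a solid torus in which $A$ is longitudinal. It misses the other annuli, and its frontier consists of $A$ and a disk $D$.

Cut $C$ along $D$ to obtain a union $C'$ of compression bodies and balls. In $C'$ the annulus $A$ is parallel into $\partial_+C'$ across $W$. So $\partial_+C'$ has a collar which contains $A$ as an annulus with one minimum circle, and which meets the other annuli vertically. Apply the inductive hypothesis to the complement of this collar, and extend the function by the collar coordinate. Finally, $C$ is obtained from $C'$ by attaching a $1$-handle away from $\B$. Extend the function over it with one critical point of index $1$, and rescale.
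\end{proof}

\begin{prop}\label{morse}
There is a Morse function $f\colon E\to[0,\infty)$ adapted to $\A$, with $f^{-1}(0)=\partial E$ and $c_1(f)-c_0(f)=t(K)$.
\end{prop}

\begin{proof}
We use two results in the form given in \cite[Section 2]{SS2}. First, by \cite{ST}, a minimal genus Heegaard splitting of $E$ untelescopes to a strongly irreducible generalized Heegaard splitting
\[
E=(V_1\cup W_1)\cup\cdots\cup(V_l\cup W_l).
\]
Here $V_k$ and $W_k$ are unions of compression bodies with $\partial_+V_k=\partial_+W_k$, $\partial_-W_k=\partial_-V_{k+1}$ and $\partial_-V_1=\partial E$, and
\begin{equation}\label{index}
\sum_k\big(\chi(\partial_-V_k)-\chi(\partial_+V_k)\big)=2t(K).
\end{equation}
Second, the surfaces of such a splitting can be isotoped to meet a properly embedded incompressible surface only in curves essential in both.

Choose a position in which all curves of intersection with $\A$ are essential in $\A$, and their number is least. Then $\A$ meets each compression body $C$ in annuli, which are incompressible because their cores are meridians of $K$. None has its boundary in $\partial_-C$. Otherwise, by Remark \ref{facts}(a), an innermost such annulus either is a boundary-parallel component of $\A$ or can be pushed across $\partial_-C$ to remove two curves.

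Apply Lemma \ref{level} to each $V_k$, and upside down to each $W_k$. After adding constants these functions fit together to give $f$. Its critical points of index $0$ and $1$ are those in the $V_k$, so \eqref{index} gives $c_1(f)-c_0(f)=t(K)$.
\end{proof}

\begin{thm}\label{cut}
There are splittings $\Hf_i$ of $K_i$, for $1\leq i\leq n$, such that $\sum x(\Hf_i)\leq t(K)$ and one of the following holds:
\begin{enumerate}
\item $\sum g(\Hf_i)\leq t(K)$;
\item $\sum g(\Hf_i)\leq t(K)+1$, and some $\Hf_j$ has a thick surface of genus at least two.
\end{enumerate}
\end{thm}

\begin{proof}
Take $f$ from Proposition \ref{morse}, perturbed so that its critical points and critical circles lie at distinct heights.

We first adjust $f$ above the annuli. Let $\kappa$ be the highest maximum circle of $\A$, and let $\Sigma$ be the component of a level surface lying just above $\kappa$. It is a closed surface disjoint from $\A$, so it lies in some $E_j$. It contains a copy of $\kappa$, which is non-zero in $H_1(E)$ and hence non-separating in $\Sigma$. The connected set $\A\cup\partial E$ lies on the lower side of $\Sigma$. So $\Sigma$ bounds, on its upper side, a submanifold $U\subset E_j$ disjoint from $\A\cup\partial E$.

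Suppose $\Sigma$ is a torus. The function $f|_U$ increases inwards along $\partial U$, so it gives a handle decomposition of $U$ on a collar of $\partial U$. Hence the Heegaard genus $h$ of $U$ satisfies $h-1\leq c_1(f|_U)-c_0(f|_U)$. Replace $f|_U$ by a function coming from a genus $h$ Heegaard splitting, with $c_0=0$ and $c_1=h-1$, keeping the critical heights distinct. If $\Sigma$ is not a torus, leave $f$ unchanged. Now $t'=c_1(f)-c_0(f)$ is at most $t(K)$, and one of the following holds:
\begin{itemize}
\item[(i)] $U$ is a solid torus containing just two critical points, of indices $2$ and $3$;
\item[(ii)] $E_j$ contains a closed component of a regular level of genus at least two.
\end{itemize}

Next we pass to the summands. Each torus $\partial E_i$ is foliated by meridians of $K_i$ on which $f$ is constant. Recover $(S^3,K_i)$ by capping these circles with disks, and extend $f|_{E_i}$ to be constant on each disk. As the height increases, the sublevel sets in the pairs $(S^3,K_i)$ change in the following ways, and otherwise only by collars.
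\begin{itemize}
\item At height $0$, each of the $2(n-1)$ annuli into which $\partial\A$ cuts $\partial E$ gives a marked $0$-handle.
\item A critical point of index $k$ gives a plain $k$-handle.
\item Near a minimum circle there are coordinates $(\theta,y,z)\in S^1\times\mathbb{R}^2$ in which $f=z+\text{const}$ and $\A=\{z=y^2\}$. On the side $z\geq y^2$ a new solid torus appears. Together with the capping disks it forms a marked $0$-handle. On the side $z\leq y^2$ the capping disks form a marked $2$-handle attached along the circle.
\item Dually, a maximum circle gives a marked $3$-handle on the side below it and a marked $1$-handle on the side above it. The belt curve of this $1$-handle is a copy of the circle.
\end{itemize}
Thus each $(S^3,K_i)$ is built from handles. Let $\Hf_i$ be the splitting given by Lemma \ref{handles}. Then $\sum x(\Hf_i)=t'$.

Suppose $\A$ has $m$ minimum circles. Each annulus of $\A$ has both ends at height $0$, so there are $m+n-1$ maximum circles. In total there are $m+2(n-1)$ marked $0$-handles and $m+n-1$ marked $1$-handles, and so
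\[
\sum g(\Hf_i)=n+t'+(m+n-1)-(m+2n-2)=t'+1.
\]
In case (ii) this gives conclusion (2).

In case (i), consider the stage of $(S^3,K_j)$ just before the marked $1$-handle at $\kappa$ is attached. The boundary component which receives this handle is the torus $\Sigma$ compressed along $\kappa$, so it is a twice-punctured sphere. On its upper side it bounds a ball, consisting of a collar, the marked $1$-handle and $U$. The knot meets this ball in an arc whose exterior is homeomorphic to $U$, so the arc is unknotted. We can therefore replace the marked $1$-handle and the two handles of $U$ by a single marked $3$-handle. By Lemma \ref{handles} this lowers $g(\Hf_j)$ by one and preserves $x(\Hf_j)$, giving conclusion (1).
\end{proof}

\begin{rmk}
Cutting a generalized Heegaard splitting along the decomposing annuli is the method of \cite{SS1} and \cite{SS2}. For prime summands, the inequalities $\sum x(\Hf_i)\leq t(K)$ and $\sum g(\Hf_i)\leq t(K)+1$ also follow from the Additivity Theorem of \cite{TT1}. The dichotomy in Theorem \ref{cut} is what makes our final bound exact.
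\end{rmk}

\section{Zigzag knots}

We now construct knots of tunnel number $L$ which absorb $L-1$ trefoil summands at no cost. The mechanism of absorption is the one behind the examples of \cite{Mor1}, \cite{Nog} and \cite{LQ}: ghost arcs of one summand are cancelled by bridges of the other. Here it is repeated in many layers, and the main task is to show that every layer contributes to the tunnel number. For a pair or punctured surface $X$, we write $X^\circ$ for the exterior of the $1$-manifold or of the punctures.

\begin{conv}\label{pieces}
Let $B$ be the ball with two trivial arcs formed by joining marked $0$-handles $(B_1,\tau_1)$ and $(B_2,\tau_2)$ with a plain $1$-handle. Put $P=\partial B$, $\partial\tau_1=\{q_1,q_2\}$ and $\partial\tau_2=\{q_3,q_4\}$. Let $\sigma$ be the homeomorphism of $B$ which gives $B_1$ a half turn about the axis of the $1$-handle, reversing $\tau_1$, and which is the identity on $B_2$.

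Let $Y^-$ be the product piece over $P$ with a marked $1$-handle joining $q_2$ to $q_3$. Its positive boundary is a twice-punctured torus $S$. By Lemma \ref{normal}, $V=B\cup_PY^-$ is a solid torus with one trivial arc. The belt curve $\omega\subset S$ of the marked $1$-handle is a meridian of $V$.

The group $\pi_1(B^\circ)$ is free on meridians $\mu_1,\mu_2$ of $\tau_1,\tau_2$, and $\sigma_*$ inverts $\mu_1$ and fixes $\mu_2$. With suitable orientations,
\[
\pi_1(V^\circ)=\langle\mu_1,\mu_2,u\mid u\mu_1u^{-1}=\mu_2\rangle.
\]
\end{conv}

\begin{lem}\label{torus}
For each $N\geq3$ there are a homomorphism $\rho_N\colon\pi_1(V^\circ)\to\Sym(N)$ and a simple closed curve $\lambda_N\subset S^\circ$ such that:
\begin{enumerate}
\item $\rho_N(\mu_1)$ is a transposition;
\item the image of $\pi_1(S^\circ)$ is transitive;
\item $\rho_N(\lambda_N)=1$;
\item $\lambda_N$ and $\omega$ have algebraic intersection number $\pm1$.
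\end{enumerate}
\end{lem}

\begin{proof}
The $(N,N-1)$ torus knot has group $\langle y,z\mid y^N=z^{N-1}\rangle$ and meridian $y^{-1}z$. The assignment $y\mapsto(1\,2\cdots N)$, $z\mapsto(1\,2\cdots N-1)$ defines a transitive representation which sends the meridian to a transposition. Torus knots have $(1,1)$-decompositions. Identify one side of such a decomposition with $V$, and let $\rho_N$ be the restricted representation. Then (1) holds, and (2) holds because $\pi_1(S^\circ)$ surjects onto the knot group. Let $\lambda_N$ bound a meridian disk of the other solid torus which misses the knot. This gives (3), and (4) holds because the ambient manifold is $S^3$.
\end{proof}

\begin{definition}\label{zigzag}
Let $Y$ be the double of $Y^-$ along $S$, so that both of its boundary spheres are copies of $P$. For $L\geq1$, take copies $Y_1,\ldots,Y_L$ of $Y$ and a mirror copy $\overline B$ of $B$, and form the closed pair
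\[
M_L=B\cup Y_1\cup_\sigma Y_2\cup_\sigma\cdots\cup_\sigma Y_L\cup\overline B,
\]
where the first and last gluings are by the identity of $P$. Let $S_k\subset Y_k$ be the copy of $S$. Cut $M_L$ along every $S_k$ and reglue by a Dehn twist about $\lambda_N$. The resulting $1$-manifold is the \emph{zigzag knot} $K(L,N)$.
\end{definition}

\begin{obs}\label{shape}
The tori $S_k$ cut the pair, before or after regluing, into two copies of $V$ and pieces $R_1,\ldots,R_{L-1}$. Each $R_k$ is $P\times I$ with one marked $1$-handle attached on each side. Because of $\sigma$, exactly one of the four vertical arcs meets both handles. So $R_k$ contains two arcs running from $S_k$ to $S_{k+1}$. One is vertical, through $q_4$. The other goes up, over the upper handle, down, through the lower handle, and up again. It follows that $K(L,N)$ is connected, and that the arcs of the second kind join to form an arc $\alpha$ from $S_1$ to $S_L$ (a point if $L=1$).

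By Lemma \ref{torus}(4), $\omega$ has algebraic intersection number $\pm1$ with its image under the twist. So the reglued $Y_k$, with its boundary capped off, has a genus one Heegaard splitting with trivial first homology. Hence the reglued $Y_k$ is $S^2\times I$, and $K(L,N)$ is a knot in $S^3$.
\end{obs}

\begin{prop}\label{rank}
Let $K=K(L_1,N)\#\cdots\# K(L_l,N)$ and $L=L_1+\cdots+L_l$. If $N>5L+1$, then $r(K)\geq L+1$.
\end{prop}

\begin{proof}
Form the connected sum of the pairs $M_{L_i}$ at points of the arcs $\tau_1\subset B$, and let $E_0$ be the exterior of the resulting knot. It contains $L$ disjoint copies $S_1^\circ,\ldots,S_L^\circ$ of $S^\circ$, and $E(K)$ is obtained by regluing along them. We will find a cover of $E_0$ with large first homology, and show that regluing changes this homology very little. All homology has coefficients in $\Ft$.

Consider the group
\[
\Lambda=\langle m,u_1,\ldots,u_L\mid m^2=1,\ u_1mu_1^{-1}=\cdots=u_Lmu_L^{-1}\rangle.
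\]
Let $\psi_k\colon\pi_1(V^\circ)\to\Lambda$ send $\mu_1$ to $m$ and $u$ to $u_k$. All the $\psi_k$ have the same restriction $\psi$ to $\pi_1(B^\circ)$, and $\psi\sigma_*=\psi$ because $m^2=1$. Map the group of the $k$th copy of $Y^\circ$ to $\Lambda$ by folding $Y$ onto $Y^-\subset V$ and applying $\psi_k$. On the end balls use $\psi$. These maps agree on all copies of $P^\circ$, and they send the meridians along which the connected sums are taken to $m=m^{-1}$. By van Kampen's theorem they define an epimorphism $\pi_1(E_0)\to\Lambda$.

Define $\rho\colon\Lambda\to\Sym(N)$ by $\rho(m)=\rho_N(\mu_1)$ and $\rho(u_k)=\rho_N(u)$, so that $\rho\psi_k=\rho_N$. Let $\widetilde E_0$ be the corresponding connected $N$-fold cover of $E_0$. Let $W=\Ft^N$ be the permutation module, and let $W_0$ be the $(N-1)$-dimensional subspace fixed by the transposition $\rho(m)$. In $W\rtimes\Sym(N)$, the subgroup $W_0$ is abelian, has exponent two, and commutes with $\rho(m)$. So for all $v_0,\ldots,v_L\in W_0$ the assignment
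\[
m\mapsto\rho(m)v_0,\qquad u_k\mapsto\rho(u_k)v_k
\]
defines a lift of $\rho$ to $W\rtimes\Sym(N)$. Such lifts correspond to cocycles, so $\dim Z^1(\pi_1(E_0);W)\geq(L+1)(N-1)$. The action is transitive, so the coboundaries have dimension $N-1$. By Shapiro's lemma,
\begin{equation}\label{big}
\dim H_1(\widetilde E_0)=\dim H^1(\pi_1(E_0);W)\geq L(N-1).
\end{equation}

By Lemma \ref{torus}(2) the preimage $\widetilde S_k$ of $S_k^\circ$ is connected. Both boundary curves of $S_k^\circ$ map to transpositions. So $\widetilde S_k$, once capped off, covers the torus with two simple branch points, and it has genus two by the Riemann--Hurwitz formula. By Lemma \ref{torus}(3), $\lambda_N$ lifts to $N$ disjoint closed curves. The product of the Dehn twists about them is a lift of the twist about $\lambda_N$, and it fixes $\partial\widetilde S_k$ pointwise.

Let $\phi$ be the resulting homeomorphism of $\Sf=\bigcup_k\widetilde S_k$. The boundary curves of $\Sf$ span a subspace of codimension $4L$ in $H_1(\Sf)$, and $\phi_*$ is the identity there. So $\phi_*-\mathrm{id}$ has rank at most $4L$.

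Regluing $\widetilde E_0$ along $\Sf$ by $\phi$ gives a connected $N$-fold cover $\widetilde E$ of $E(K)$. Let $\R$ be $\widetilde E_0$ cut along $\Sf$, and let $i_\pm$ be induced by the two inclusions of $\Sf$ in $\R$. There is a Mayer--Vietoris sequence
\[
H_1(\Sf)\xrightarrow{\ i_+-i_-\ }H_1(\R)\longrightarrow H_1(\widetilde E_0)\longrightarrow H_0(\Sf)\longrightarrow H_0(\R).
\]
In the corresponding sequence for $\widetilde E$, the first map is $i_+-i_-\phi_*$ and the last map is the same. The ranks of the two first maps differ by at most $4L$, so \eqref{big} gives $\dim H_1(\widetilde E)\geq L(N-5)$.

If $r(K)\leq L$, then the index $N$ subgroup $\pi_1(\widetilde E)$ is generated by $N(L-1)+1$ elements. Then $L(N-5)\leq N(L-1)+1$, that is, $N\leq5L+1$.
\end{proof}

\begin{definition}
A knot $J\subset S^3$ is \emph{$(L,b)$-layered} if there are concentric spheres $Q_1,\ldots,Q_L$, each meeting $J$ in $2b$ points, with the following properties.
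\begin{itemize}
\item Each of the two end balls meets $J$ in $b$ trivial arcs.
\item The shell between $Q_k$ and $Q_{k+1}$ meets $J$ in $2b$ arcs running from $Q_k$ to $Q_{k+1}$. All are monotone with respect to the radial height except one, which has exactly one maximum and one minimum.
\item The exceptional arcs join to form an arc $\beta$ from $Q_1$ to $Q_L$ (a point if $L=1$).
\end{itemize}
\end{definition}

\begin{obs}\label{trefoils}
A sum of at most $L-1$ trefoils is $(L,1)$-layered. Indeed, a trefoil or an unknot can be tied in a vertical arc using one maximum and one minimum.
\end{obs}

\begin{prop}\label{absorb}
If $J$ is $(L,b)$-layered, then $K(L,N)\# J$ has an $(L,b)$-decomposition.
\end{prop}

\begin{proof}
Thicken the surfaces $S_k$ and $Q_k$ to collars in which the knots are vertical, and extend $\alpha$ and $\beta$ slightly past the outermost collars. Form the connected sum by replacing the ball $\eta(\alpha)$ with the exterior of $\eta(\beta)$, so that $S_k$ is matched with $Q_k$. (Reverse the order of the spheres if the orientations require it.) Then $S_k$ and $Q_k$ combine to form a torus $S_k'$ which meets the knot in $2b$ points.

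Each of the two end pieces is the union, along a once-punctured disk, of a copy of $V$ and a ball with $b$ trivial arcs. So it is a solid torus with $b$ trivial arcs. We claim that the piece between $S_k'$ and $S_{k+1}'$ is obtained from a product piece over $S_k'$ by attaching one plain $1$-handle and one plain $2$-handle. The collars are products and can be ignored.

In $R_k$, take $\eta(\alpha)$ to consist of the two marked handles and three vertical columns in $P\times I$. What remains of $R_k$ is $P'\times I$ with one vertical arc, where $P'$ is $P$ with three disks removed. Along $\alpha$, the lateral boundary of $\eta(\alpha)$ consists of five annuli: vertical, upper, vertical, lower, vertical. The upper and lower ones are the sides of the two handles.

The $k$th shell is obtained from a product piece over $Q_k$ by attaching a marked $0$-handle and a plain $1$-handle at the minimum, and then a plain $2$-handle and a marked $3$-handle at the maximum. Take $\eta(\beta)$ to consist of the two marked handles and three vertical columns. Along $\beta$, its lateral boundary again consists of five annuli: vertical, upper, vertical, lower, vertical. The upper one lies on the $3$-handle, and the lower one, $A$, lies on the $0$-handle. What remains of the shell is $(Q_k'\sqcup A)\times I$ with a plain $1$-handle and a plain $2$-handle attached on top, where $Q_k'$ is $Q_k$ with a disk removed.

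Choose the gluing so that it matches the two sequences of annuli. Then $P'\times I$ and $(Q_k'\sqcup A)\times I$ are joined along the three vertical annuli to form a product piece over $P'\cup Q_k'\cup A=S_k'$. This proves the claim.

The feet of a plain $1$-handle can be slid off earlier plain $2$-handles without crossing the knot. So all $L-1$ of the $1$-handles can be attached before the $2$-handles. The intermediate surface has genus $L$ and gives the required decomposition.
\end{proof}

\begin{cor}\label{block}
Let $N>5L+1$. Then $K(L,N)$ is prime and has tunnel number $L$, and its sum with any $j$ trefoils, $0\leq j\leq L-1$, has an $(L,1)$-decomposition.
\end{cor}

\begin{proof}
The last statement follows from Observation \ref{trefoils} and Proposition \ref{absorb}. Its case $j=0$, together with Proposition \ref{rank}, gives $t(K(L,N))=L$. If $K(L,N)$ were composite, the case $j=L-1$ would give a sum of $L+1$ non-trivial knots with tunnel number at most $L$. This is impossible by \cite{SS1}, or by Theorem \ref{cut} and Corollary \ref{unknot}.
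\end{proof}

\begin{lem}\label{pretzel}
For each $L\geq1$ there is a prime $(L,2)$-layered knot $J_L$ with $t(J_L)=L$.
\end{lem}

\begin{proof}
Let $J_L$ be the pretzel knot of type $(3,\ldots,3)$ if $L$ is even, and of type $(3,\ldots,3,1)$ if $L$ is odd, with $L+1$ entries equal to $3$. Its standard diagram is reduced, alternating and prime, so $J_L$ is prime \cite{Men}.

Draw the twist regions as horizontal rows, one above another, closed up by two vertical strands. Place the spheres $Q_k$ between consecutive rows of three crossings. The end balls contain rational tangles, hence two trivial arcs each. In each intermediate row both arcs run from bottom to top. Either one can be pulled straight and made monotone, and the other then winds about it with one maximum and one minimum. Making these choices along a single strand shows that $J_L$ is $(L,2)$-layered. In this position $J_L$ has $L+1$ maxima, so $t(J_L)\leq L$.

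Deleting three consecutive half twists preserves the number of Fox $3$-colorings, and such moves turn $J_L$ into the unlink with $L+1$ components. So $J_L$ has $3^{L+1}$ colorings. A coloring is a crossed homomorphism from the knot group to $\mathbb{Z}/3$, and is determined by its values on a generating set. Hence $r(J_L)\geq L+1$ and $t(J_L)\geq L$.
\end{proof}

\section{The Main Result}

\begin{thm}\label{main}
Let $K_1,\ldots,K_n$ be non-trivial knots in $S^3$. Put $d=\max_it(K_i)$ and $s=\sum_it(K_i)$. Then
\[
t(K_1\#\cdots\# K_n)\ \geq\ \max\Big\{\,d,\ \Big\lceil\frac{ds}{2d-1}\Big\rceil\Big\}.
\]
In particular, $s\leq2\,t(K_1\#\cdots\# K_n)-1$.
\end{thm}

\begin{proof}
We may assume $n\geq2$. Write $t=t(K_1\#\cdots\# K_n)$. The inequality $t\geq d$ follows from Schirmer's theorem \cite[Theorem 4.1]{Sch2}, which says that $t(K\# K')\geq t(K)$ for all knots $K,K'\subset S^3$. It remains to prove $ds\leq(2d-1)t$.

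Take the splittings $\Hf_i$ of Theorem \ref{cut}, and put $\delta_i=t(K_i)-x(\Hf_i)$. Then
\begin{equation}\label{one}
s-t\leq\sum\delta_i,
\end{equation}
and by Corollary \ref{unknot},
\begin{equation}\label{two}
\delta_i\leq d-1.
\end{equation}
Put $h_i=g(\Hf_i)$, except that in case (2) of Theorem \ref{cut} we put $h_j=g(\Hf_j)-1$. Then $\sum h_i\leq t$, and every $h_i$ is non-negative by Proposition \ref{key}(1). We claim that
\begin{equation}\label{three}
\delta_i\leq\max\{0,h_i-1\}.
\end{equation}
To see this, apply Proposition \ref{key}(2) to a thick surface $H_0$ of $\Hf_i$ of largest genus. It gives $\delta_i\leq g(\Hf_i)-g(H_0)$. If $g(\Hf_i)=0$, then $\delta_i\leq0$. If $g(\Hf_i)>0$, then $g(H_0)\geq1$ by the definition of net genus. For the exceptional index $j$ we have $g(H_0)\geq2$. This proves \eqref{three}.

If $\delta_i>0$, then \eqref{two} and \eqref{three} give
\[
d\,\delta_i=(d-1)\delta_i+\delta_i\leq(d-1)(h_i-1)+(d-1)=(d-1)h_i.
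\]
The inequality $d\,\delta_i\leq(d-1)h_i$ also holds when $\delta_i\leq0$. Summing over $i$ and using \eqref{one}, we obtain $d(s-t)\leq(d-1)t$, as required. The last statement follows because $d/(2d-1)>1/2$.
\end{proof}

The examples ``$2+1=2$'' of Morimoto and ``$3+2=3$'' of Nogueira both satisfy $t=ds/(2d-1)$. In fact the bound is attained in every case.

\begin{thm}\label{sharp}
For all integers $s\geq d\geq1$ there are prime knots $K_1,\ldots,K_n$, for some $n$, whose tunnel numbers have maximum $d$ and sum $s$, and for which equality holds in the first inequality of Theorem \ref{main}.
\end{thm}

\begin{proof}
Fix $N>5d+1$. By Theorem \ref{main} we only need upper bounds. If $s\leq2d-1$, take $K(d,N)$ and $s-d$ trefoils. Their sum has tunnel number at most $d$ by Corollary \ref{block}.

Otherwise write $s=k(2d-1)+q$, with $k\geq1$ and $0\leq q<2d-1$. For $L\leq d$, call the family consisting of $K(L,N)$ and $L-1$ trefoils an \emph{$L$-block}. Its tunnel numbers add up to $2L-1$, and its connected sum has an $(L,1)$-decomposition. Take $k$ copies of the $d$-block. If $q=2L-1$, add an $L$-block. If $q=2L>0$, add an $L$-block and one more trefoil, which has a $(1,1)$-decomposition.

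The resulting family has maximum $d$ and sum $s$. Its connected sum has a $(g,1)$-decomposition, where $g=kd$ if $q=0$ and $g=kd+\lfloor q/2\rfloor+1$ if $q>0$. Since $dq/(2d-1)>q/2$ for $q>0$, we have $g\leq\lceil ds/(2d-1)\rceil$ in both cases.
\end{proof}

\begin{cor}\label{triples}
Let $a\geq b\geq1$ and $c$ be integers. There are knots $K_1,K_2\subset S^3$ with $t(K_1)=a$, $t(K_2)=b$ and $t(K_1\# K_2)=c$ if and only if
\[
\max\{a,b+1\}\leq c\leq a+b+1.
\]
\end{cor}

\begin{proof}
Theorem \ref{main} gives $c\geq a$ and $c>(a+b)/2\geq b$, and the upper bound is the elementary one. Kobayashi and Rieck \cite{KR} construct, for any $a,b\geq1$, knots whose exteriors have Heegaard genera $a+1$ and $b+1$ and whose sum has exterior of genus $a+b+2$. This realizes $c=a+b+1$.

Suppose $\max\{a,b+1\}\leq c\leq a+b$, and fix $N>5c+1$. Let $K_1=K(a,N)$, so that $t(K_1)=a$. Let $K_2$ be the sum of $c-a$ copies of $K(1,N)$ and $a+b-c$ trefoils. This is a sum of $b$ non-trivial knots with $(1,1)$-decompositions. So $t(K_2)\leq b$, and equality holds by Theorem \ref{main} with $d=1$.

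Since $a+b-c\leq a-1$, the sum of $K_1$ with the trefoils has an $(a,1)$-decomposition. Hence $K_1\# K_2$ has a $(c,1)$-decomposition. On the other hand, its group surjects onto the group of the knot obtained by omitting the trefoils, which has rank at least $c+1$ by Proposition \ref{rank}. Therefore $t(K_1\# K_2)=c$.
\end{proof}

\begin{cor}\label{ratio}
Every finite family of non-trivial knots has degeneration ratio less than $1/2$. For every $L\geq1$ there are prime knots $K_1,K_2$ with $t(K_1)=t(K_2)=L$ and $t(K_1\# K_2)=L+1$. So the supremum of the degeneration ratio is $1/2$, even among pairs of prime knots.
\end{cor}

\begin{proof}
The first statement is contained in Theorem \ref{main}. For the second, take $K_1=K(L,N)$ with $N>5L+1$, and $K_2=J_L$. Both are prime and have tunnel number $L$, by Corollary \ref{block} and Lemma \ref{pretzel}. By Proposition \ref{absorb} their sum has an $(L,2)$-decomposition, so $t(K_1\# K_2)\leq L+1$. Theorem \ref{main} gives the reverse inequality.
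\end{proof}

For three or more summands, Theorem \ref{sharp} prescribes the maximum and the sum of the tunnel numbers but not the individual values, and the extremal families contain many trefoils. We do not know the answer to the finer problem.

\begin{ques}
Given positive integers $a_1,\ldots,a_n$ with $n\geq3$, what is the least value of $t(K_1\#\cdots\# K_n)$ among knots with $t(K_i)=a_i$?
\end{ques}

Finally, Schirmer's inequality has an easy counterpart for the rank of the knot group, because the group of a sum retracts onto the group of each summand \cite[Section 4]{Sch2}. We know of no such argument for the second term in Theorem \ref{main}.

\begin{ques}
Does Theorem \ref{main} remain true when $t(\cdot)$ is replaced throughout by $r(\cdot)-1$?
\end{ques}

A negative answer would produce a knot in $S^3$ whose exterior has rank smaller than its Heegaard genus.

\end{document}
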